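# The Lorentzian Lichnerowicz conjecture for real-analytic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed real-analytic Lorentzian manifold of dimension at least three whose conformal group is essential is conformally flat. No assumption is made on the topology of the manifold or on the group, which may be discrete.

## 1. Introduction

A group of conformal transformations is *essential* if it preserves no smooth metric in the conformal class. By the Ferrand–Obata theorem, the round sphere is the only closed Riemannian manifold with essential conformal group. The *Lorentzian Lichnerowicz conjecture*, which goes back to D'Ambra and Gromov [DG], asserts that a closed Lorentzian manifold of dimension $n\ge3$ with essential conformal group is conformally flat. The analogous statement is false in higher signature [Fr].

The best previous results are the following.

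* Pecastaing [P1] proved the conjecture for smooth metrics with an essential action of a connected simple Lie group. He obtained partial results for solvable groups [P2].
* Melnick and Pecastaing [MP] proved it for analytic manifolds with finite fundamental group.
* Frances and Melnick [FM2] proved it for analytic three-manifolds when the identity component of the conformal group is essential.
* Dumitrescu, Frances, Melnick, Pecastaing and Zeghib [DFMPZ] proved that on a closed analytic manifold that is not conformally flat, every conformal vector field is *locally* inessential.
* The locally homogeneous case is studied in [Me] and [LMZ].

We prove the full conjecture in the analytic category.

**Theorem.** *Let $(M,g)$ be a closed connected real-analytic Lorentzian manifold of dimension $n\ge 3$. If $g$ is not conformally flat, then the whole group $\mathrm{Conf}(M,g)$ preserves a $C^\infty$ metric conformal to $g$.*

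This settles Conjectures 1 and 2 of [DFMPZ] for analytic metrics. For such metrics it also gives the alternative proposed in [P1]: the identity component of $\mathrm{Conf}(M,g)$ either appears in the Adams–Stuck–Zeghib list of isometry groups [AS, Z1], or embeds locally in $\mathrm{SO}(2,n)$. We do not treat $C^\infty$ metrics.

**Outline.** Apart from one case with large local isotropy, we construct an invariant analytic foliation by null hypersurfaces. Leafwise derivatives of the curvature then give an invariant metric off finitely many compact leaves, unless the curvature is polynomial along the leaves (§4). We treat the compact leaves in §5 and the polynomial case in §7. The foliation is constructed, and the proof completed, in §8.

We borrow several ideas. Producing isotropy from recurrence is due to Gromov and Frances, and stable hyperplanes are due to Zeghib [Z2]. Null foliations attached to the curvature appear in [MP, DFMPZ]. The grading in §3 is the boost weight of relativists, and the normalization in §4 is modelled on that of Kempf and Ness.

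## 2. Conventions and quoted results

Assume that $g$ is not conformally flat. Let $\Omega\not\equiv0$ be the Weyl tensor $W$ if $n\ge4$, and the Cotton tensor if $n=3$. We show that every closed subgroup $G\subset \mathrm{Conf}(M,g)$ is inessential.

By averaging, we may assume that **$G$ is noncompact**. For the same reason we may pass to open subgroups of finite index, and to finite characteristic covers with the group of all lifts. We do so freely. In particular, $G$ preserves an orientation and a time orientation.

Fix the Riemannian metric $h=g+2T^\flat\otimes T^\flat$, with $T$ unit timelike. Lengths, boundedness and the symbols $|\cdot|,\lesssim,\asymp$ refer to $h$.

Let $\mathcal D$ be the bundle of densities whose positive sections $s$, called *scales*, correspond to the conformal metrics $g_s=s^2g$. The volume of $g_s$ is $s^n$.

Let $\mathfrak l$ be the Lie algebra of conformal fields on $\widetilde M$. Every local conformal field extends to an element of $\mathfrak l$ [Am]. Write $\mathfrak l_x$ for the isotropy algebra at $x$ and $\rho:\mathfrak l_x\to\mathfrak{co}(T_x\widetilde M)$ for its linear representation.

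*Natural* means invariant under $G$ and under local conformal flows. *Generic* means outside the zero set of a nonzero analytic function on $\widetilde M$.

A *boost* is a rank-two element of $\mathfrak{so}(1,n-1)$ with nonzero real eigenvalues. A *null rotation* is a nonzero nilpotent element; its *axis* is its unique invariant null line. We use the following elementary fact.

**(N)** Commuting null rotations have the same axis. If both are eigenvectors of $\mathrm{ad}\,A$, with $A\in\mathfrak{co}(1,n-1)$, their eigenvalues are equal.

We quote the following results.

**(F1)** [FM1, Thm 1.2] Every element of $\mathfrak l_x$ is linearizable at $x$. Thus $\rho$ is injective. Nonzero elements of $\mathfrak{co}(1,n-1)$ have rank at least two. Hence a nonzero conformal field cannot vanish on a hypersurface, and it has no zero if it is everywhere null.

**(F2)** ([Gr]; see [FM2, §3] and the proof of its recurrence proposition.) $G$ acts properly on the Cartan bundle. The germs of conformal maps fixing $x$ form an algebraic group $I_x$ of 2-jets. If $f_i\to\infty$ in $G$ and $f_ix\to x$, then the 2-jets of $f_i$ at $x$, read in a local trivialization, differ from elements of $I_x$ by factors tending to the identity. In particular, $I_x$ is noncompact almost everywhere for any finite $G$-invariant measure.

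**(F3)** [Ke] Over a perfect field $K$, a $K$-rational vector in the null cone of a representation of a connected reductive group is driven to $0$ by a one-parameter subgroup defined over $K$.

**(F4)** [Z2] A closed Lorentzian manifold with noncompact isometry group has a Lipschitz foliation by totally geodesic null hypersurfaces.

**(F5)** [Ca] For a transversely Euclidean flow on a closed manifold, the developing map is a fibration with connected fibres, and the closure of the holonomy group has abelian identity component.

**(F6)** [Ta, Sz] An analytic germ $u+cu^{j+1}+\cdots$, with $c\ne0$ and $j\ge1$, is the time-one map of a unique $C^\infty$ germ of vector field. This field is $(cu^{j+1}+\cdots)\partial_u$, and it is analytic off $0$.

**(F7)** A cooriented analytic codimension-one foliation of $M$ is a fibration over the circle or has finitely many compact leaves [Ha]. A minimal set containing no leaf with hyperbolic holonomy is a compact leaf or all of $M$ [Sa], and it carries an invariant transverse measure [DK].

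**(F8)** (Lie) A finite-dimensional Lie algebra of analytic vector fields on an interval is conjugate, near any point where it is transitive, to a subalgebra of the projective algebra $\mathfrak{sl}_2$. If it has a common zero, it is solvable.

## 3. Walker fields

### Types

For a null line field $L$, put $S=L^\perp/L$ and $N=TM/L^\perp$. The letters $\ell$ and $\eta$ denote nonzero sections of $L$ and $N^*$, and $U$ denotes a vector transverse to $L^\perp$.

The bundle $S\otimes\mathcal D$ is canonically Euclidean. A *tensor of type $(p,q)$* is a section $\tau$ of
$$(N^*)^p\otimes\mathcal D^q\otimes(S\otimes\mathcal D)^{\otimes r}.$$
It is a *scalar* if $r=0$. The canonical norm $\|\tau\|$ is a scalar of the same type as $\tau$. Sections of $L$ have type $(1,-2)$, and sections of $S^*$ have type $(0,1)$.

A second null line splits $\Omega$ into components $\Omega_p$, $-2\le p\le2$. The type of $\Omega_p$ is $(p,2-p)$ if $n\geq4$, and $(p,3-p)$ if $n=3$. The *leading component* $\psi$ is the first $\Omega_p$ that is not identically zero. It does not depend on the splitting.

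By $\mathfrak{sl}_2$-theory, a null rotation with axis $L$ raises $p$ by one and is injective in negative degrees. An opposite null rotation lowers $p$ by one, and its $p$-th power is injective in degree $p>0$.

### Weyl connections

We recall standard formulas [ČS]. Two Weyl connections differ by a 1-form $\Upsilon$, through
$$\Upsilon(X)Y+\Upsilon(Y)X-g(X,Y)\Upsilon^\sharp .$$
Under this change, the Schouten tensor $P$ changes by $-D\Upsilon+\Upsilon\otimes\Upsilon-\frac12g(\Upsilon,\Upsilon)g$. The curvature of $D$ on $\mathcal D$ is a multiple of the skew part of $P$. On $TM\otimes\mathcal D$ it is
$$R(X,Y)Z=W(X,Y)Z+P(Y,Z)X-P(X,Z)Y+g(Y,Z)P(X)^\sharp-g(X,Z)P(Y)^\sharp. \tag{1}$$
The connection $D$ splits the tractor bundle as $\mathcal T=\mathcal D^{-1}\oplus(TM\otimes\mathcal D)\oplus\mathcal D$. The conformally invariant tractor connection is
$$\nabla_X(\sigma,\mu,\nu)=\big(D_X\sigma-g(X,\mu),\ D_X\mu+\nu X+\sigma P(X)^\sharp,\ D_X\nu-P(X,\mu)\big).\tag{2}$$

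**Definition.** An analytic null line field $L$ is *Walker* if:

1. $\nabla^g_w\ell\equiv\theta w \pmod L$ for all $w\in L^\perp$ and some function $\theta$. Equivalently, $L$ is parallel for some Weyl connection $D$, which we call *adapted*.
2. $P(w,\ell)=0$ for $w\in L^\perp$. Equivalently, $\xi=(0,L,0)\subset\mathcal T$ is parallel along $L^\perp$.
3. $\Omega_p=0$ for $p<0$.

Then $L^\perp$ is tangent to an analytic foliation $\mathcal F$. Adapted connections differ by multiples of $\eta$, so the following objects are canonical:

* the line $\xi$ and the restriction of $P$ to $T\mathcal F$;
* the connection on $L$, whose curvature we denote by $F$;
* the leafwise connections on $N$ (the Bott connection), $\mathcal D$ and $S$.

Formula (1) and $R(U,\ell)\ell\in L$ give $P(\ell,w)=0$ for $w\in L^\perp$. So $P|_{T\mathcal F}$ is a tensor $P_0$ of type $(0,2)$. By (1), the curvatures of the leafwise connections vanish on pairs $(\ell,w)$. They vanish entirely on a leaf where $P_0=\Omega_0=0$. We call such a leaf *flat*.

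An analytic tensor $\tau$ of type $(p,q)$ is *basic* if $D_\ell\tau=0$. Its leafwise derivative $\partial\tau$ is then basic of type $(p,q+1)$. We call $\tau$ *polynomial* if some $\partial^j\tau$ vanishes identically.

For a leafwise path $c$, let $\Lambda(c)$ be the factor by which parallel transport multiplies $g$-lengths in $S$. Suppose that on a compact union of leaves there is a continuous, nowhere zero, leafwise parallel scalar of type $(p,q)$, with $p>0$. Put $a=q/p$. On that set, transport multiplies lengths in
$$\mathcal D,\ N^*,\ L\quad\text{by factors}\quad\asymp\Lambda^{-1},\ \Lambda^{a},\ \Lambda^{2+a}.\tag{3}$$

### Removing singularities

A *meromorphic* null line field on $\widetilde M$ is one generically spanned by an analytic vector field. We also allow the two-valued field of null eigenlines of an analytic endomorphism field that is generically a boost.

**Lemma 1.** *Let $L$ be meromorphic and generically Walker, with $D_L^j\psi=0$ for some $j$. Then $L$ extends to a Walker field on $\widetilde M$, or to two Walker fields in the two-valued case.*

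*Proof.* We first show that $\theta$ is bounded at generic points, for $|\ell|=1$. Let $\gamma$ be the $g$-geodesic with initial velocity $\ell$ at a generic point where $\psi\ne0$. It is generic except at isolated times. By analytic continuation, it remains tangent to a branch of $L$, and
$$\theta=r'/r,\qquad r''+P^g(\gamma',\gamma')r=0,\qquad r(0)=1.$$
If $|\theta(0)|$ exceeds a constant depending only on $M$, then $r$ has a simple zero at some small time $t_0$.

In a $g$-parallel frame, $\eta$, $1/r$ and $r^2\gamma'$ are $D$-parallel sections of $N^*$, $\mathcal D$ and $L$. Therefore $\psi=r^{-q}Q(v)$, where $Q\neq 0$ is a polynomial, $v=\int dt/r^2$, and $(p,q)$ is the type of $\psi$. Since $\psi$ is bounded and $q\ge0$, we get $q=0$ and $Q$ constant.

Thus $n\ge4$, $p=2$ and $W(\gamma(t_0))\ne0$. Near $\gamma(t_0)$, the analytic tensor $W_{aibj}W_c{}^i{}_d{}^j$ is a nonzero multiple of $\eta^4$. So $L$ is analytic there and $\theta$ is finite, a contradiction.

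Now let $\mathcal N$ be the bundle of null tractor lines $\mathbb R(0,\ell,*)$ with $\ell\ne0$. The horizontal lifts of $\ell^\perp$ form an analytic distribution on $\mathcal N$. In the splitting of $g$ we have $\xi=\mathbb R(0,\ell,-\theta)$, and $\xi$ lifts the leaves to integral manifolds. Choose a local analytic frame $C_i$ of the distribution, and let $E(\cdot,t)$ be the time-one flow of $\sum t_iC_i$.

Through any point $x_0$, take an analytic timelike curve $c(s)$ that is generic for small $s\ne0$. Then $\xi(c(s))$ is meromorphic in $s$. In the two-valued case this holds for both branches, because a nonnegative analytic function of one variable has an analytic square root. So $\xi(c(s))$ extends analytically in $\mathbb P\mathcal T$. Its limit lies in $\mathcal N$ because $\theta$ is bounded.

The projection of $(s,t)\mapsto E(\xi(c(s)),t)$ is an analytic chart at $x_0$. Its hypersurfaces $s=\mathrm{const}$ are leaves near $c(s)$ for $s\ne0$. By analyticity, their normal line field extends $L$. ∎

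## 4. Scales from leafwise derivatives

In §§4–7, $L$ is a natural Walker field on $M$.

Let $\tau\ne0$ be basic. If all $\partial^j\tau$ vanish at a point, then $\tau$ vanishes on the leaf through it. Such leaves form a closed, transversely discrete set, so they are compact and finite in number.

Near any leaf, write locally $\tau=u^k\tilde\tau$. Here $u$ is a first integral defining the leaf, and $\tilde\tau$ is not identically zero on it. The restriction of $\tilde\tau\,du^k$ to the leaf is the *leading coefficient* of $\tau$. It has type $(p+k,q)$.

**Lemma 2.** *Let $\tau\ne0$ be natural and basic of type $(p,q)$, with $p\ge0$ and $q>0$. Assume that $p=0$ or that $\tau$ is not polynomial. Then there is a natural continuous section $s\geq0$ of $\mathcal D$, analytic where positive, whose zero set is a finite union of compact leaves. On each of these leaves, some $\|\partial^i\tau\|^2$ has parallel leading coefficient.*

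*Proof.* If $p=0$ and $\tau$ is polynomial, take a root of the norm of its last nonzero derivative.

Otherwise put $a_j=\|\partial^j\tilde\tau\|^2$. These are locally defined up to a common positive factor. By compactness, there is $d$ such that $a_0,\dots,a_d$ have no common zero. Apply the same reasoning to $\partial^{d+1}\tau\ne0$. We obtain $d'$ such that the common zero set $\mathcal Z$ of $a_{d+1},\dots,a_{d'}$ is the finite union of the compact leaves on which $\partial^{d+1}\tilde\tau\equiv0$.

Off $\mathcal Z$, define $s$ by
$$\sum_{j=0}^{d'}(2j-2d-1)\,a_j\,s^{2d+1-2j}=0 .$$
The left side decreases from $+\infty$ to $-\infty$ with negative derivative. So there is a unique positive root, and it is analytic. It tends to zero at $\mathcal Z$.

All terms of the equation have the same type when $s\in\mathcal D$, and a common factor does not affect the root. Hence $s$ is natural. On each leaf of $\mathcal Z$, the last nonzero derivative of $\tilde\tau$ is parallel. ∎

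Two continuous nonnegative sections of $\mathcal D$, smooth where positive, can be *merged* by applying a homogeneous smoothing of the maximum function. The result is smooth and positive off their common zero set.

**Definition.** A compact flat leaf is *critical* if some natural basic scalar $\tau\ge0$ of type $(p,q)$, with $p\ge0$ and $q>0$, has a parallel leading coefficient on it, of type $(p+k,q)$ with $p+k>0$.

**Corollary 3.** *Suppose that $P_0$ and $\Omega_0$ are basic. Then one of the following holds.*

**(A)** *There is a natural continuous $s\ge0$, smooth where positive, whose zero set is a finite union of critical leaves.*

**(B)** *Every natural basic tensor with $p\ge0$ is polynomial, and those of type $(0,q)$ with $q>0$ vanish. In particular, all leaves are flat.*

*Proof.* If (B) fails, Lemma 2 applies to some tensor, after differentiating if necessary, and gives $s$. Suppose a natural basic $\tau'$ of type $(0,q)$, $q>0$, is not identically zero on a zero leaf of $s$. Merging $s$ with enough of the $\|\partial^j\tau'\|^{1/(q+j)}$ removes that leaf from the zero set. The leaves that cannot be removed in this way are critical. ∎

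## 5. Critical leaves

**Lemma 4.** *Along a $G$-invariant critical leaf $Z$, the bundles $\mathcal D$, $N$ and $L$ have trivial holonomy.*

*Proof.* Formula (3) holds on $Z$ with $a=q/(p+k)>0$. Suppose that some loop $\delta$ has $\Lambda(\delta)=\kappa<1$. We show that $G$ is compact.

On $\widetilde Z$, fix a parallel scale and a parallel section $V$ of $L$. Then $\Lambda$ becomes a function on $\widetilde Z$, with $|V|\asymp\Lambda^{2+a}$. Flatness gives a developing submersion $x:\widetilde Z\to\mathbb R^{n-2}$ with kernel $L$. It is equivariant for a representation of $\pi_1Z$ by similarities.

*Step 1: the factors $\Lambda$ of segments of $L$-lines are unbounded.*

Suppose they are bounded. Then $V$ has a complete flow $\Phi$. Conformal frames of $S$ transported along an $L$-line in $Z$ stay in a compact set, so some frame is recurrent. Hence there are $z\in\widetilde Z$, $T_i\to\infty$ and $\gamma_i\in\pi_1Z$ such that $\gamma_i^{-1}\Phi^{T_i}z\to z$ and the similarities defined by $\gamma_i$ tend to the identity.

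Base $\delta$ at $z$, and let $c:[0,\infty)\to\widetilde Z$ lift its iterates, so that $c(m)=\delta^mz$. Put $x(t)=x(c(t))$. Then
$$\Lambda(c(t))\asymp\kappa^t,\qquad |x(t)|+|x'(t)|\lesssim\kappa^{-t}.$$

**Claim.** Let $c_1$ have speed $\lesssim1$, with $x(c_1(t))=x(t)$, $\Lambda(c_1(t))\asymp\kappa^t$ and $c_1(0)=\Phi^{T(0)}z$. Then $c_1(t)=\Phi^{T(t)}c(t)$ with $T$ continuous. For large $t$, the corresponding $L$-segment $J_t$ has length at most a constant $C$ independent of $T(0)$.

To prove this, note that $\xi^\perp/\xi$ is flat along $Z$ by (2). Taking first components identifies its parallel sections with the polynomials $A|x|^2+B\cdot x+B_0$.

Fix a transverse line field along $Z$. On $\widetilde Z$, let $\zeta=(0,U,0)$ point in this direction, normalized by $\langle\zeta,(0,V,0)\rangle=1$. Then $\vartheta=\nabla\zeta \bmod\xi$ is a 1-form with values in these polynomials. The value of $\vartheta_y(V)$ at $x(y)$ is $-1$. Compactness of $Z$ and (3) give
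$$|\vartheta_y(w)(x)|\lesssim |w|\,\Lambda(y)^{-2-a}\big(1+\Lambda(y)|x-x(y)|\big)^2.$$

Moreover $d\vartheta(\ell,w)=0$ for $w\in TZ$. Indeed, this tractor curvature consists of $W(\ell,w)U \bmod L$ and the Cotton component $C(\ell,w,U)$. The first vanishes on a flat leaf, and so does the second if $n=3$. If $n\ge4$, the Cotton tensor is a multiple of the divergence of $W$. The component in question then involves only derivatives of $\Omega_p$ for $p<0$ and leafwise derivatives of $\Omega_0$, so it vanishes too.

Apply Stokes' formula to the surface swept out by the segments $J_s$, $s\le t$, and evaluate at $x(t)$:
$$|T(t)|\le C_{J_0}\kappa^{-2t}+C'\kappa^{-2t}\int_0^t\kappa^{-as}\,ds\le C_{J_0}\kappa^{-2t}+C''\kappa^{-(2+a)t}.$$
So $T$, which exists locally, can be continued for all time. The length of $J_t$ is $\asymp\kappa^{(2+a)t}|T(t)|$. Since $a>0$, the Claim follows.

For large $i$ we have $|\gamma_ix(t)-x(t)|\le\varepsilon_i\kappa^{-t}$, with $\varepsilon_i\to0$. A uniformly small displacement of $\gamma_ic$ therefore gives a path $c_1$ as in the Claim, with constants independent of $i$. It follows that $\delta^{-m}\gamma_i\delta^m$ lies in a fixed finite set for all $m\ge m(i)$. So there are only finitely many distinct $\gamma_i$.

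Two distant returns with the same $\gamma_i$ lie in the same plaque. Hence the $L$-line of $z$ is closed in $\widetilde Z$. Apply the Claim with $c_1=c$ and $T(0)$ equal to $m$ periods. It gives closed $L$-lines of length at most $C/m$ for every $m$, which is absurd.

*Step 2: closed $L$-lines with $\Lambda\ne1$ exist and are finite in number.*

Consider an $L$-segment all of whose initial pieces have $\Lambda\le1$. Its holonomy is a similarity, and it is defined on a transverse disc of uniform radius.

By Step 1 there are segments with $\Lambda$ arbitrarily small. On such a segment, mark the last points where $\Lambda=4^{-i}$. If there are enough marked points, two of them are very close. The holonomy between them contracts a transverse disc into itself, and this gives a closed line with $\Lambda\ne1$.

Every attracting closed line has a point from which $\Lambda\le1$ forever. So its basin contains a ball of uniform radius. The basins are disjoint, so there are finitely many such lines. The same holds for repelling lines.

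*Step 3: $G$ is compact.*

We may assume that $G$ preserves one such line $C_0$. The filtration
$$\xi\subset\Pi\subset\Pi^\perp\subset\xi^\perp\subset\mathcal T,\qquad \Pi=(0,L,*),$$
is parallel along $C_0$. On the five quotients, the eigenvalues of the holonomy have the distinct moduli $\Lambda^{1+a},\Lambda^{-1},1,\Lambda,\Lambda^{-1-a}$. So the filtration splits $G$-invariantly.

Since $L=TC_0$ has nontrivial holonomy, there is a unique vector field $X$ on $C_0$ with $D_\ell X=\ell$. It has no zero, since it would have positive derivative at every zero. Together with the leading coefficient of $\tau$, it gives $G$-invariant norms on all five quotients. Thus $G$ preserves a norm on $\mathcal T|_{C_0}$, and it is compact by (F2). ∎

**Lemma 5.** *Let $Z$ be a $G$-invariant critical leaf, with associated scalar $\tau$. Assume one of the following:*

1. *$\mathcal F$ has trivial holonomy along $Z$;*
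2. *$F=0$;*
3. *$\tau$ is parallel along all leaves.*

*Then some $G$-invariant neighbourhood of $Z$ carries a $G$-invariant smooth scale and a $G$-invariant function $\chi\sim|u|^\beta$, with $\beta>0$.*

Here $u$ defines $Z$, and $\sim$ means equality up to a smooth positive factor.

*Proof.* By Lemma 4, $G$ acts by characters on the parallel sections of $N^*$ and $\mathcal D$ along $Z$. It preserves the leading coefficient, of type $(p+k,q)$. It also preserves the parallel volume form of the compact manifold $Z$, of type $(-1,n)$. These types are linearly independent, so both characters are trivial.

We first construct objects that are analytic off $Z$ and whose germs along $Z$ are $G$-invariant.

*Trivial holonomy.* The nearby leaves are compact. Integrating $\tau^{n/q}$ over them gives an invariant transverse density of weight $1+pn/q$, and hence an invariant measure of full support. So each element of $G$ preserves the leaves near $Z$. Take $u$ to be a first integral, $\chi=|u|$, and the scale $(\tau/u^kdu^p)^{1/q}$.

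*Nontrivial holonomy.* By Lemma 4, $L$ is a transversely Euclidean flow on $Z$. The closure of its holonomy group is amenable, being closed in $\mathrm{Isom}(\mathbb R^{n-2})$. Its identity component is abelian by (F5). So this holonomy group is amenable as an abstract group, and virtually solvable by the Tits alternative. The kernel in $\pi_1Z$ acts freely and properly on a fibre of the developing map, so it is cyclic. Thus $\pi_1Z$ is virtually solvable.

The holonomy germs of $\mathcal F$ along $Z$ are tangent to the identity. Germs with orders of tangency $i\ne j$ have a commutator of order $i+j$, so they cannot lie in a virtually solvable group. Hence all nontrivial holonomy germs have the same order $j$, and each is determined by its coefficient of $u^{j+1}$. In particular they commute.

Elements of $G$ induce transverse germs that are tangent to the identity and normalize the holonomy. They therefore centralize it. By (F6), there is a closed form $dw$ defining $\mathcal F$ off $Z$, with $G$-invariant germ, such that $|dw|\sim|u|^{-j-1}$. Put
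$$s=(\tau/|dw|^p)^{1/q}\sim|u|^{b},\qquad b=\frac{k+p(j+1)}q>0,$$
where $|dw|$ is now viewed as a positive scalar of type $(1,0)$.

In case 2, $L$ has a positive parallel section $V$ near $Z$, with invariant germ. Take
$$\chi=s\,(V/|dw|)^{1/2}\sim|u|^{b+(j+1)/2}.$$

In case 3, $\ell_1=s^{-2}|dw|$ is a leafwise parallel section of $L$. Write $D\ell_1=\omega\otimes\ell_1$. Then $\omega$ vanishes on $T\mathcal F$ and equals $-(2b+j+1)\,du/u$ plus a smooth form. Take $\chi=|\omega/dw|\sim|u|^j$.

In both cases $s\chi^{-b/\beta}$ is a smooth scale.

*From germs to neighbourhoods.* Fix $\varepsilon_0$ such that the sets $\{\chi\le\varepsilon\}$, $\varepsilon\le\varepsilon_0$, are collars. Suppose that $f\in G$ preserves such a collar with $\varepsilon<\varepsilon_0$, together with our objects on it. By analytic continuation, $f$ does the same on a slightly larger collar. The property is also closed in $\varepsilon$, so it holds up to $\varepsilon_0$. ∎

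## 6. Null rotations

Consider the condition
$$F|_{T\mathcal F}=0\quad\text{and}\quad F(\ell,\cdot)=0.\tag{$*$}$$
Under $(*)$, $F$ is a natural tensor of type $(1,1)$. It is basic because $dF=0$.

**Lemma 6.** *Assume $(*)$. Suppose that, for $x$ in a set of positive measure, some $Y\in\mathfrak l_x$ is everywhere tangent to $\mathcal F$ and $\rho(Y)$ is a null rotation. Then $F=0$.*

*Proof.* Work in a foliation box with first integral $u$ and plaques $H_u$. By $(*)$ there is a leafwise parallel scale. It makes each $H_u/L$ Riemannian, and $\ell=\operatorname{grad}u$ is leafwise parallel.

Let $\mathfrak k\subset\mathfrak l$ consist of the fields tangent to $\mathcal F$. For $B\in\mathfrak k$, let $\bar B$ be its class in $S$, and let $c_B$ be the dilation part of $DB$. Since $DB$ acts trivially on $N$, it acts on $L$ by $2c_B$. Invariance of the connection on $L$ gives $2\,dc_B=-F(B,\cdot)$. So $c_B$ depends only on $u$, and $\bar B$ is a homothetic field on $H_u/L$.

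Let $\mathfrak a_u$ consist of the $Y\in\mathfrak k$ of the form $\varphi\ell$ along $H_u$. By (F1), $\varphi$ determines $Y$. For such $Y$ we have $c_Y(u)=c_Y'(u)=0$. Thus $\varphi$ is a function on $H_u/L$, and
$$[B,Y]=(\bar B\varphi-2c_B\varphi)\,\ell\quad\text{on }H_u.\tag{4}$$

A null rotation as in the hypothesis induces a homothetic field with zero 1-jet at a point, so it lies in $\mathfrak a_u$. Hence, on some interval, the $\mathfrak a_u$ form a nonzero analytic vector bundle.

Let $Y_u$ be a section of this bundle, with $Y_u=\varphi_u\ell$ on $H_u$, and put $\dot Y=dY_u/du$. Differentiate the identities $\bar Y_u|_{H_u}=0$ and $c_{Y_u}(u)=0$, and use that $DY_u$ is skew along $H_u$. This gives
$$\overline{\dot Y}=\operatorname{grad}\varphi_u,\qquad c_{\dot Y}=0\qquad\text{on }H_u.\tag{5}$$
So $\operatorname{grad}\varphi_u$ is a Killing field and a gradient, and is therefore parallel. By (4), $[\dot Y,Y_u]=\|\operatorname{grad}\varphi_u\|^2\ell$ on $H_u$. Rescaling either this bracket or $Y_u$, we obtain $V_u\in\mathfrak a_u$ equal to $\ell$ on $H_u$.

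By (4), $[B,V_u]=-2c_B(u)V_u$. As $\mathrm{ad}\,B$ has finitely many eigenvalues, $c_B$ is constant. So $[B,\dot V_u]=-2c_B\dot V_u$ for all $B\in\mathfrak k$.

By (5), $Y_u=\dot V_u$ is a section of $\mathfrak a_u$. Taking $B=\dot Y$ gives $[\dot Y,Y_u]=0$, so $\varphi_u$ is constant and $\dot V_u\in\mathbb RV_u$. Thus one nonzero conformal field $V$ is tangent to $L$ on an open set. There $DV\in\mathfrak{co}$ has rank at most one, so $DV=0$. Hence $F=0$. ∎

## 7. The polynomial case

**Lemma 7.** *Suppose that $G$ preserves a smooth, nowhere zero, leafwise parallel scalar $\tau$ of type $(p,q)$, with $p>0$ and $q\ge0$. Then there is a point $x$ such that $\Lambda$ is bounded above on the leafwise paths starting at $x$.*

*Proof.* Changing an adapted connection by $\varphi\eta$ changes $D\tau$ by $-(2p+q)\varphi\eta\otimes\tau$. So there is a unique adapted $D$ with $D\tau=0$, and $G$ preserves it.

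Write $f^*g=e^{-2\lambda_f}g$ and $a=q/p$. Then $df$ multiplies lengths in $N$ by a factor $\asymp e^{a\lambda_f}$. By the Cartan decomposition, at each point there is a null hyperplane $E_f$ on which $|df|\le e^{-\lambda_f}$.

*Suppose the $\lambda_f$ are not uniformly bounded.* Using inverses if necessary, choose $f_i$ and maximum points $x_i\to x$ of $\lambda_{f_i}$ such that $\lambda_{f_i}(x_i)\to+\infty$. Since $N$ is not contracted, $E_{f_i}(x_i)\to T_x\mathcal F$.

Let $c$ be a leafwise path from $x$. Approximate its $D$-development by curves in $E_{f_i}(x_i)$. These are the developments of paths $c_i\to c$ starting at $x_i$. The developments of $f_ic_i$ have length tending to zero, and therefore so do the paths $f_ic_i$. As $f_i$ commutes with parallel transport,
$$\log\Lambda(c)=\lim\big(\lambda_{f_i}(c_i(1))-\lambda_{f_i}(x_i)\big)\le0 .$$

*Suppose the $\lambda_f$ are uniformly bounded.* Take $f_i\to\infty$. By properness, $|df_i|\to\infty$ uniformly. The actions of $df_i^{\pm1}$ on $L$, $S$ and $N$ stay bounded. So, up to bounded factors preserving $L$, $df_i$ is the exponential of a large null rotation with axis $L$. Consequently the continuous hyperplane fields $E_{f_i}$ converge uniformly to $T\mathcal F$, and every limit of $df_i/|df_i|$ has the form $\eta\otimes\ell$.

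Let $x_i\to x$ maximize $|df_i|$. Approximate a leafwise path $c$ from $x$ by paths $c_i$ from $x_i$ tangent to $E_{f_i}$. The paths $f_ic_i$ have bounded speed and subconverge to a leafwise path $c'$. We have $\Lambda(c')\asymp\Lambda(c)$, with constants independent of $c$. By (3),
$$1\ge\lim\frac{|df_i(c_i(1))|}{|df_i(x_i)|}\asymp\Lambda(c)^a\Lambda(c')^{2+a}\asymp\Lambda(c)^{2+2a}.\qquad∎$$

**Proposition 8.** *Assume (B) and $(*)$. Suppose there is a nonzero natural basic tensor with $p>0$ and $q\ge0$. Then $G$ is inessential.*

*Proof.* The squared norm of the last nonzero derivative is a natural leafwise parallel scalar $\tau\neq0$ of type $(p,q)$, with $p>0$ and $q\ge0$. Choose it with $q>0$ if possible.

If $\mathcal F$ is minimal, it suffices to find a smooth leafwise parallel scale. Indeed, $G$ multiplies such a scale by constants and preserves its total volume.

**Case 1: $q>0$ is impossible.** Then $F=0$.

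If $\tau$ has no zero, $\omega=\tau^{1/p}$ is a $G$-invariant closed nonsingular form defining $\mathcal F$. If $\tau$ vanishes on a leaf, the transverse measure $\tau^{1/p}$ forces that compact leaf to have trivial holonomy. Then $\mathcal F$ is a fibration, and a finite-index subgroup of $G$ preserves every leaf. So such a form $\omega$ exists in this case too.

The adapted connection with $D\omega=0$ is flat on $\mathcal D$, because $F=0$. So $\log\Lambda(c)=\int_c\beta$ for a smooth closed 1-form $\beta$ on $M$.

Let $x$ be given by Lemma 7. A loop $\gamma$ at $x$ is homotopic to a leafwise path followed by a transverse segment of length $\lesssim|\int_\gamma\omega|$. Applying this to $\gamma^{\pm1}$ gives
$$\Big|\int_\gamma\beta\Big|\lesssim1+\Big|\int_\gamma\omega\Big|.$$
Thus $\beta$ is cohomologous to a multiple of $\omega$. This gives a smooth leafwise parallel scale $s$.

If $\mathcal F$ is minimal, we are done. Otherwise it is a fibration. Rescale $s$ by a function on the base so that $s^n$ pushes forward to $\omega$. This determines $s$ uniquely, so $s$ is invariant.

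**Case 2: $q>0$ and $\mathcal F$ is a fibration.** Fibre integration of $\tau^{n/q}$ gives a $G$-invariant measure of full support on the base. If $\tau$ has no zero, this measure is smooth and positive. If $\tau$ has zeros, a finite-index subgroup of $G$ acts trivially on the base. In either case there is an invariant transverse density $\nu$ of weight $p$ with the same zeros as $\tau$, counted with multiplicity. Then $(\tau/\nu)^{1/q}$ is an invariant smooth scale.

**Case 3: $q>0$ and $\mathcal F$ is not a fibration.**

*There is no compact leaf.* A compact leaf $Z$ would be critical. By (F7), it would have nontrivial holonomy, and we could assume it is $G$-invariant. Lemma 5 gives an invariant collar with an invariant metric.

By (F2), for almost every $x$ in the collar, the identity component of $I_x$ contains an unbounded sequence with bounded conformal factors. This group preserves $L$, $\tau$, and the adapted connection with $D\tau=0$. So it embeds algebraically in $(\mathbb R_{>0}\times \mathrm O(n-2))\ltimes\mathbb R^{n-2}$. If it met $\mathbb R^{n-2}$ trivially, the conformal factor would be a proper function on it. Hence there is $Y\in\mathfrak l_x$ with $\rho(Y)$ a null rotation.

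Along a transverse $D$-geodesic from $x$, $Y$ is a Jacobi field with $Y(0)=Y''(0)=0$ and $Y'(0)\in L^\perp$. Its transverse component therefore vanishes to order three. By (F8), for generic $x$ the field $Y$ is tangent to $\mathcal F$.

Lemma 6 now gives $F=0$. By Lemma 4, $L$ has a positive parallel section $V$ near $Z$. The scalar $\tau V^{q/2}$ has type $(p+q/2,0)$ and defines an invariant transverse measure of full support near $Z$. This contradicts the nontrivial holonomy of $Z$.

*Holonomy is subexponential.* As there is no compact leaf, $\tau$ has no zero. By Lemma 7 and (3), holonomy derivatives are bounded below along leafwise paths from some point $x$. So the closure of its leaf contains no hyperbolic holonomy: otherwise we could enter the domain of a contraction and iterate it. By (F7), $\mathcal F$ is minimal and has an invariant transverse measure $\mu$, of full support and without atoms.

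Fix a transverse flow. Its segments of $\mu$-measure $\varepsilon$ have lengths between two positive constants, which tend to $0$ with $\varepsilon$. The distortion of holonomy on these segments, per unit of leafwise length, therefore tends to $0$ with $\varepsilon$. By (3), it follows that
$$|\log\Lambda(c)|=o(\text{length of }c)\quad\text{uniformly.}\tag{6}$$

*We have $F=0$.* Otherwise let $\partial^dF$ be its last nonzero derivative. By minimality it has no zero.

Suppose $d\ge1$. Follow a leafwise path, $h$-orthogonal to $L$, that develops to a straight line along which $\partial^{d-1}F$ is nonconstant. The section $\|\partial^{d-1}F\|/\|\partial^dF\|$ of $\mathcal D^{-1}$ is bounded. So $\Lambda\lesssim1/r$ at large Euclidean distance $r$. The length of the path is then $\lesssim\log r$. The path therefore continues forever and contradicts (6).

Suppose $d=0$. Choose a leafwise field $X$ with $F(U,X)>0$ everywhere, where $U$ generates the transverse flow. Carry a transverse segment of small measure along an $X$-orbit for time $t$. The integral of $F$ over the resulting rectangle is $\gtrsim t$. Up to sign, it is the logarithm of the holonomy of $L$ around the boundary. That is $o(t)$ by (3) and (6), a contradiction.

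*Conclusion.* The connection with $D\tau=0$ is now flat on $N^*$, so $\mathcal F$ is transversely affine. In the coordinate $w=\int d\mu$ on a transversal, the holonomy contains a dense set of small translations, defined on a fixed interval. These are affine maps, and by continuity so are all small translations. They form a local one-parameter group of affine maps. So $dw$ is a smooth nonsingular form, and $(\tau/dw^p)^{1/q}$ is a smooth leafwise parallel scale. ∎

## 8. Proof of the Theorem

A *bounded scale* is a natural bounded section of $\mathcal D$ that is defined, analytic and positive on an open set of full measure.

### 8.1. There is no bounded scale

In this case all homogeneous polynomial invariants of $\Omega$ of positive degree vanish. Apply (F3) over the field of meromorphic functions on $M$. Over this field, $g$ has Witt index at most one. So we get a meromorphic null line field $L$ for which $\psi=\Omega_p$ has $p\in\{1,2\}$. A nonzero $\Omega_x$ cannot have only positive degrees for two different null lines. Hence $L$ is natural.

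*$L$ is generically Walker.* At a generic point, let $w$ be a unit vector, and view $\nabla_w^gL\in\mathrm{Hom}(L,S)$ as an opposite null rotation. In a parallel frame along the geodesic with velocity $w$, the degree-zero component of $\Omega$ is
$$t^p(\nabla^g_wL)^p\psi/p!+O(t^{p+1}).$$
The derivatives of $\Omega$ are bounded, so
$$|\nabla^gL|^p\,|\psi|\lesssim1.\tag{7}$$

The tensor $A=\nabla_\ell^g\ell \bmod L$ is natural of type $(-2,3)$. By (7), $\|A\|^{p/2}\|\psi\|$ is bounded, and it has type $(0,q')$ with $q'>0$. As there is no bounded scale, $A=0$.

The trace-free part $A'$ of $w\mapsto\nabla^g_w\ell$ on $S$ is then natural of type $(-1,2)$. The same argument with $\|A'\|^p\|\psi\|$ gives $A'=0$. This proves condition 1 of the definition.

For $X,Y\in L^\perp$, formula (1) gives $P(Y,\ell)X-P(X,\ell)Y\in L$. This proves condition 2 if $n\ge4$.

If $n=3$, it shows that $A''=P(\cdot,\ell)$ is a natural tensor on $S$ of type $(-1,3)$. Locally the Cotton tensor is a binary quartic, with $L$ as a root of multiplicity $p+2$. The ring of analytic germs is factorial. By Gauss's lemma, the quartic is divisible by $o^{p+2}$, where $o$ is a primitive analytic spinor representing $L$. Then $|\psi|\lesssim|o|^{p+2}$, while $|A''|\lesssim|o|^{-2}$. Since $p\le2$, the scalar $\|A''\|^p\|\psi\|$ is bounded, and so $A''=0$.

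*$L$ extends.* The tensor $D_L^p\psi$ has type $(0,q')$ with $q'>0$. We check that it is bounded. Let primes denote derivatives in a $g$-parallel frame along an $L$-geodesic.

For $p=1$, it is a combination of $\psi'$ and $\theta\psi$, and (7) suffices. For $p=2$, it is a combination of $\psi''$, $\theta^2\psi$, $\theta'\psi$ and $(\theta\psi)'$. The first three are bounded by (7) and $\theta'=-\theta^2+O(1)$. The last is bounded because $\theta\psi$ is a fixed linear function of the components of $\nabla^g\Omega$: for $w\in L^\perp$, the degree-one component of $\nabla^g_w\Omega$ is $(\nabla^g_wL)\psi$.

Hence $D_L^p\psi=0$, and by Lemma 1, $L$ is Walker on $M$.

All natural analytic tensors of type $(0,q')$ with $q'>0$ vanish. This gives $P_0=0$ and $(*)$. Lemma 2 then forces (B). The last nonzero $D_L^j\psi$ is basic, with first index $p-j>0$. So Proposition 8 applies.

### 8.2. There is a bounded scale, and the generic isotropy is not reductive

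From now on let $s$ be a bounded scale. The measure $s^n$ is finite and invariant. By (F2), for almost every $x$, the algebra $\rho(\mathfrak l_x)$ is the Lie algebra of a noncompact algebraic subgroup of $\mathrm O(1,n-1)$. Its unipotent radical is the kernel of its trace form, so it depends meromorphically on $x$.

Suppose this radical is generically nonzero. It consists of null rotations with a common axis $L_x$. The field $L$ is natural and meromorphic.

Work with the metric $g_s$ near a generic point $x$. Take $Y\in\mathfrak l_x$ with $\nabla Y=\ell\wedge b$ at $x$, where $b\in L^\perp$ is spacelike. This null rotation acts trivially on tensors of every type $(p,q)$. An invariant linear map from $L^\perp$ to such tensors therefore kills $\ell$, and an invariant linear map from $T_xM$ also kills $b$. In particular, natural tensors are basic, and $\nabla_bL\subset L$.

The zero set $\Sigma$ of $Y$ has tangent space $\ell^\perp\cap b^\perp$. Along $\Sigma$, the endomorphism $\nabla Y$ is parallel, and hence so is $L$. Thus $\nabla_wL\subset L$ for all $w\in L^\perp$. The Schouten tensor of $g_s$ commutes with $\nabla Y$, so it preserves $L$. Finally, $\nabla Y$ annihilates $\psi$, so $p\ge0$. By Lemma 1, $L$ is Walker on $M$.

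Next we check $(*)$. Invariance of $F$ under $\ell\wedge b$ gives $F(\ell,\cdot)=0$ and $F(b,L^\perp)=0$. Along $\Sigma$, the scalar $\|\nabla Y\|$ of type $(1,-1)$ is parallel. On scalars of this type, the Levi-Civita and adapted connections agree along the leaves. Since the Bott connection is flat, $F|_{T\Sigma}=0$. So $(*)$ holds.

Apply Corollary 3. In case (B), Proposition 8 applies with the tensor $\psi$.

In case (A), let $s_1$ be the section obtained. If it has no zero, we are done. Otherwise $\mathfrak l$ preserves a leaf, so it induces a solvable algebra on transversals. The transverse component of $Y$ has a double zero at the generic point $x$. By (F8), this component vanishes identically. Lemma 6 gives $F=0$.

Lemma 5 now provides an invariant smooth scale and an invariant function $\chi$ near each zero leaf of $s_1$. We patch these scales with $s_1$, using cutoff functions of $\chi$. The result is a $G$-invariant smooth scale.

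### 8.3. There is a bounded scale, and the generic isotropy is reductive

By the Cartan decomposition, at generic points
$$\rho(\mathfrak l_x)=\mathfrak{so}(E_x)\oplus\mathfrak c_x,\qquad \mathfrak c_x\subset\mathfrak{so}(E_x^\perp),$$
where $E_x$ is Lorentzian of locally constant dimension $m+1\ge2$. Noncompactness holds at all generic points, because the signature of the trace form is locally constant there.

Suppose two Walker fields $L^\pm$ have a common leaf $Z$. Their adapted connections differ by a form $\Upsilon$ with $\Upsilon(\ell)=0$ on $Z$. On scalars of type $(p,q)$ along $Z$, the two connections differ by $(p+q)\Upsilon$.

**Lemma 9.** *Let $H,Q_\pm\in\mathfrak l$ preserve $L^+$, $L^-$ and a common leaf $Z$. Suppose that $[H,Q_\pm]=\pm Q_\pm$ and that $Q_\pm$ is not everywhere tangent to $\mathcal F^\mp$. Then $\Upsilon|_{TZ}\not\equiv0$.*

*Proof.* Consider a transversal to $\mathcal F^\mp$ through $Z$. There $Q_\pm$ induces a field vanishing at $Z$ to some order $r_\pm+1\ge1$. The field induced by $H$ vanishes at $Z$ with some derivative $\mu_\pm$. The bracket relation gives $r_\pm\mu_\pm=\pm1$, so $\mu_+\ne\mu_-$. But $\mu_\pm$ is determined by $H$ and the Bott connection of $\mathcal F^\mp$ along $Z$. Hence the two Bott connections differ. ∎

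#### The case where $m\ge2$ on some open set

On that set, $\mathfrak{so}(E)$-invariance shows that $E^\perp$ is integrable and totally geodesic for $g_s$. It also shows that $E$ is integrable and umbilic with parallel mean curvature. So $g_s$ is locally a warped product. Thus $g$ is locally conformal to a product $X\times X'$, where $X$ is tangent to $E$ and has constant curvature by Schur's lemma.

As $\Omega\ne0$ is $\mathfrak{so}(E)$-invariant, we have $n\ge4$, and the analytic density $\tau=g(W,W)$ is not identically zero.

The Killing fields of $X$ form an ideal $\mathfrak s\subset\mathfrak l$. It is perfect, so it is invariant under all derivations of $\mathfrak l$. Since $\mathrm{Aut}(\mathfrak l)$ has finitely many components, we may assume that all lifts of elements of $G$ preserve $\mathfrak s$.

**$X$ flat.** By (F1), each nonzero null translation $Q\in\mathfrak s$ has no zero. So it spans a Walker field on $\widetilde M$, for which $\tau$ is basic. The isotropy permutes these line fields transitively. Hence the densities $\|\partial^j\tau\|^2$ do not depend on $Q$, are natural, and descend to $M$.

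The construction of Lemma 2 uses only these densities. It gives a natural section of $\mathcal D$ on $M$ whose zero set consists of leaves common to all the foliations. On such a leaf, one nonzero scalar of type $(k,q)$, with $k+q>0$, is parallel for all the connections. This contradicts Lemma 9, applied to two null translations and the boost of their plane. So the section has no zero.

If $X$ is not flat, then $\mathfrak s$ is semisimple. Contracting $(Y,Y')\mapsto g(Y,Y')$ with the Killing form gives a natural analytic section $\sigma$ of $\mathcal D^{-2}$. After multiplying $\sigma$ by a constant, $g/\sigma$ is the product metric on our open set. It suffices to show that $\sigma$ has no zero.

**$X$ anti-de Sitter.** Here $\mathfrak s=\bigwedge^2\mathbb R^{2,m}$. By analytic continuation and passage to limits, every isotropy algebra $\mathfrak s_z$ contains $\bigwedge^2v^\perp$ for some $v\ne0$.

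If $v$ is null, this subalgebra contains commuting elements of opposite nonzero weights under one of its elements. That contradicts (F1) and (N). For the same reason $\mathfrak s_z\ne\mathfrak s$.

So $v$ is not null, and the tangent space to the orbit is the irreducible module $v^\perp$. On it, $g$ is a multiple of the standard form. The multiple is nonzero, since totally null subspaces have dimension at most one. Hence $\sigma(z)\ne0$.

**$X$ de Sitter.** Suppose that $\sigma$ has a zero. Consider the component of $\{\sigma>0\}$ containing our open set. On it, $g/\sigma$ is locally a product as above, by analyticity. A nonzero regular level of the invariant function $\sigma^2\tau$ in this component is a closed Lorentzian manifold. It is locally the product of $X$ with a Riemannian manifold, and its isometry group is noncompact.

Take the foliation given by (F4). Its null direction satisfies $R(\ell,w)\ell\in\mathbb R\ell$ for $w\perp\ell$. This forces $\ell\in E$, as one sees by taking $w\in E\cap\ell^\perp$.

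Restrict the foliation to a leaf of $E$, and develop the universal cover of that leaf into de Sitter space in $\mathbb R^{1,m+1}$. Each leaf of the restriction develops into a hyperplane $v^\perp$, with $v=(1,v')$ null.

Fix one such leaf $A$. It is complete for a Riemannian metric of the closed manifold, so paths in the unit sphere of $v^\perp/v$ lift to it. Thus $A$ maps onto this sphere. Let leaves $A_i$, with vectors $v_i$, converge to $A$ from one side. Let $\nu$ be a limit of $(v_i-v)/|v_i-v|$. It is a nonzero element of $v^\perp/v$. So there is a path in $A$ on which $\langle\cdot,\nu\rangle$ takes both signs.

For large $i$, the leaf $A_i$ stays on one side of $A$ along this path. So $\langle\cdot,v_i\rangle=\langle\cdot,v_i-v\rangle$ has constant sign on it, a contradiction.

#### The case where $m=1$ at all generic points

Let $H_x\in\mathfrak l_x$ be the boost with eigenvalues $\pm1$, and let $L^\pm_x$ be its null eigenlines.

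*Step 1: the pair $L^\pm$ is meromorphic.*

Differentiating $H_y(y)=0$ shows that $E_x$ is tangent to the $\mathfrak l$-orbit. So $\mathrm{ad}\,H_x$ has simple eigenvalues $\pm1$, with eigenvectors $Q_\pm$, and its other eigenvalues are zero. Then
$$\mathfrak i=\mathrm{span}(Q_+,Q_-,[Q_+,Q_-])$$
is an ideal of $\mathfrak l$. For a suitable constant $\varepsilon$, the field $K=[Q_+,Q_-]-\varepsilon H_x$ centralizes $\mathfrak i$.

Every point $y$ near $x$ is reached from the zero set of $H_x$ by the flows of $Q_\pm$. Hence $H_y\in H_x+\mathfrak i$, and $\mathfrak i$ and $K$ are locally independent of $x$.

If $K\ne0$ or $\varepsilon=0$, then evaluation is generically injective on $\mathfrak i$. In that case $H_y$ is the unique element of $H_x+\mathfrak i$ vanishing at $y$. It is meromorphic in $y$, with constant eigenvalues, as required.

Otherwise $\mathfrak i\cong\mathfrak{sl}_2$ has two-dimensional generic orbits, and its isotropy line is meromorphic. We are done if this line is generically hyperbolic.

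It remains to exclude the possibility that every such ideal is an $\mathfrak{sl}_2$ whose isotropy is elliptic on some open set. Take one of them, $\mathfrak i_1$. Choose a generic analytic arc along which its isotropy changes from hyperbolic to elliptic at a point $z$. Just after $z$, the boost belongs to another such ideal $\mathfrak i_2$, which commutes with $\mathfrak i_1$. Just before $z$, the isotropy of $\mathfrak i_2$ is not hyperbolic. So both isotropy lines have nilpotent limits $\mathbb RY_1$ and $\mathbb RY_2$ at $z$. The $\rho(Y_j)$ are commuting null rotations, with common axis $L$.

Complete $Y_j$ to a basis of $\mathfrak i_j$ with $[X_j,Y_j]=Y_j$, $[X_j,Z_j]=-Z_j$ and $[Y_j,Z_j]=X_j$. The vector $X_j(z)$ lies in both the kernel and the image of $\rho(Y_j)$, so it lies in $L$. Hence a nontrivial combination of $X_1$ and $X_2$ vanishes at $z$. By (N), we may take it to be $A=X_1+X_2$.

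The eigenvalues of $\rho(A)$ on $L$, $S$ and $N$ have real parts $c+1$, $c$ and $c-1$, for some $c$. The vector $Z_1(z)$ is nonzero, because $\mathfrak{sl}_2$ does not embed in the centralizer of a null rotation. It lies in $\ker\rho(Y_2)\subset L^\perp$ and has eigenvalue $-1$. So $c\in\{-1,-2\}$.

By (F1), in one time direction the flow of $A$ keeps a neighbourhood of $z$ bounded and shrinks its volume to zero. This contradicts the invariance of the bounded, almost everywhere positive density $s^n$.

*Step 2: conclusion.*

Boost invariance annihilates natural tensors with $p\ne0$, including those built from $g_s$. So $L^\pm$ are generically Walker, $\psi=\Omega_0$, and natural tensors with $p=0$ are basic. By Lemma 1, after passing to a finite cover, $L^+$ and $L^-$ are natural Walker fields on $M$. Case (A) of Corollary 3 holds for both.

A finite sum of suitable even powers of the $\|\partial_+^j\psi\|$ is a natural analytic density whose zero set is a finite union of leaves of $\mathcal F^+$. Apply the same construction to this density, using $\mathcal F^-$. The new density vanishes exactly on a finite union of common leaves. Merge a root of it with the two sections from Corollary 3. We obtain a natural section of $\mathcal D$ that is smooth and positive off finitely many common leaves, each critical for both fields.

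Suppose there is such a leaf $Z$. By Lemma 4, both connections on $\mathcal D|_Z$ have trivial holonomy. So $\Upsilon|_{TZ}$ is exact, and it vanishes at some point of $Z$. Both Schouten tensors vanish on $TZ$, so
$$D\Upsilon=\Upsilon\otimes\Upsilon-\tfrac12g(\Upsilon,\Upsilon)\,g\quad\text{on }TZ.$$
Since $\Upsilon(\ell)=0$, this is an ordinary differential equation for $\Upsilon|_{TZ}$ along every path in $Z$. Hence $\Upsilon|_{TZ}\equiv0$, which contradicts Lemma 9.

So the section has no zero, and it is a smooth invariant scale. This completes the proof of the Theorem. ∎

## References

[Am] A. M. Amores, *Vector fields of a finite type G-structure*, J. Differential Geom. 14 (1979).

[AS] S. Adams, G. Stuck, *The isometry group of a compact Lorentz manifold I, II*, Invent. Math. 129 (1997).

[Ca] Y. Carrière, *Flots riemanniens*, Astérisque 116 (1984).

[ČS] A. Čap, J. Slovák, *Parabolic Geometries I*, AMS, 2009.

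[DFMPZ] S. Dumitrescu, C. Frances, K. Melnick, V. Pecastaing, A. Zeghib, *A local Lorentzian Ferrand–Obata theorem for conformal vector fields*, arXiv:2511.03713.

[DG] G. D'Ambra, M. Gromov, *Lectures on transformation groups: geometry and dynamics*, Surveys in Differential Geometry, 1991.

[DK] B. Deroin, V. Kleptsyn, *Random conformal dynamical systems*, GAFA 17 (2007).

[FM1] C. Frances, K. Melnick, *Formes normales pour les champs conformes pseudo-riemanniens*, Bull. Soc. Math. France 141 (2013).

[FM2] C. Frances, K. Melnick, *The Lorentzian Lichnerowicz conjecture for real-analytic, three-dimensional manifolds*, arXiv:2108.07215.

[Fr] C. Frances, *About pseudo-Riemannian Lichnerowicz conjecture*, arXiv:1211.0635.

[Gr] M. Gromov, *Rigid transformations groups*, in Géométrie différentielle, Hermann, 1988.

[Ha] A. Haefliger, *Variétés feuilletées*, Ann. Scuola Norm. Sup. Pisa 16 (1962).

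[Ke] G. Kempf, *Instability in invariant theory*, Ann. of Math. 108 (1978).

[LMZ] T. Leistner, L. Mehidi, A. Zeghib, *Locally conformally homogeneous Lorentzian spaces*, arXiv:2602.02723.

[Me] L. Mehidi, *Conformal quotients of plane waves, and Lichnerowicz conjecture in a locally homogeneous setting*, preprint.

[MP] K. Melnick, V. Pecastaing, *The conformal group of a compact simply connected Lorentzian manifold*, J. Amer. Math. Soc. 35 (2022).

[P1] V. Pecastaing, *Lorentzian manifolds with a conformal action of SL(2,R)*, Comment. Math. Helv. 93 (2018).

[P2] V. Pecastaing, *Conformal actions of solvable Lie groups on closed Lorentzian manifolds*, arXiv:2307.05436.

[Sa] R. Sacksteder, *Foliations and pseudogroups*, Amer. J. Math. 87 (1965).

[Sz] G. Szekeres, *Regular iteration of real and complex functions*, Acta Math. 100 (1958).

[Ta] F. Takens, *Normal forms for certain singularities of vectorfields*, Ann. Inst. Fourier 23 (1973).

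[Z1] A. Zeghib, *The identity component of the isometry group of a compact Lorentz manifold*, Duke Math. J. 92 (1998).

[Z2] A. Zeghib, *Isometry groups and geodesic foliations of Lorentz manifolds, Part I*, GAFA 9 (1999).
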